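\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,enumerate,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newenvironment{proof}{\noindent{\it Proof. }}{\hfill$\Box$\par\medskip}
\newcommand{\bx}{\mathrm{box}}
\newcommand{\saturate}{\mbox{\sf saturate}}

\title{Planar Graphs Have No Universal Point Sets\\ of Linear Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study {\em strips}, the plane 3-trees obtained by attaching subgraphs to
the left and to the right of a path whose nodes share two neighbors. A strip
can be drawn on a given point set without wasting points only if the set is
suitably aligned with that path, and we show that no point set is aligned with
all the paths it has to serve. We give two applications: (1) for all large $n$,
a point set that supports a crossing-free straight-line drawing of every
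$n$-node planar graph has at least $n\cdot 2^{(\log n)^{1/15}}$ points, and
(2) the same bound, up to an additive constant, holds for superpatterns of the
213-avoiding permutations. The first result answers in the negative the
question whether universal point sets of linear size exist. The best previous
lower bound was $(1.293-o(1))n$.
\end{abstract}

\section{Introduction}
In an {\em orderly spanning tree} of a plane graph, as defined by Chiang, Lin,
and Lu~\cite{CLL}, the non-tree neighbors of each node form one block to the
left of its children and one block to the right. Each root path therefore has
two sides, which can be described by two linear orders. This structure, and the
freedom to choose among the three orderly spanning trees of a Schnyder
realizer, are used in~\cite{CLL} to obtain compact drawings and encodings. The
present paper uses similar two-sided paths as a tool for lower bounds.

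\subsection{Application 1}
A set $P$ of points in the plane is {\em $n$-universal} if every $n$-node planar
graph has a crossing-free straight-line drawing with its nodes on points of
$P$. Let $U(n)$ be the least size of an $n$-universal set. Whether $U(n)=O(n)$
is a long-standing question of graph drawing; see~\cite{Mohar} and Problem~45
of~\cite{TOPP}.

The grid drawings of de Fraysseix, Pach, and Pollack~\cite{FPP} and
Schnyder~\cite{Schnyder90} give $U(n)=O(n^2)$. Bannister, Cheng, Devanny, and
Eppstein~\cite{BCDE} obtained $n^2/4-\Theta(n)$ through a reduction to
permutation patterns. Using that reduction, Gordon~\cite{Gordon} recently proved
$U(n)\le n^{1+o(1)}$. For planar 3-trees, Fulek and T\'oth~\cite{FT} had earlier
obtained $O(n^{3/2}\log n)$. Linear size is known to suffice for outerplanar
graphs~\cite{GMPP}, and for planar graphs that are bipartite or have maximum
degree three~\cite{FSSS}.

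All previous lower bounds are linear. Chrobak and Karloff~\cite{CK} proved
$U(n)\ge 1.098n$ for large $n$. Kurowski~\cite{Kurowski} raised the coefficient
to $1.235-o(1)$, and Scheucher, Schrezenmaier, and Steiner~\cite{SSS} raised it
to $1.293-o(1)$. Cardinal, Hoffmann, and Kusters~\cite{CHK} showed $U(n)>n$ for
each $n\ge 15$. We prove in Theorem~\ref{thm:main} that
\[
 U(n)\ \ge\ n\cdot 2^{(\log n)^{1/15}}
\]
for all sufficiently large $n$, even if only planar 3-trees have to be drawn.
Thus $U(n)$ is not linear, and it is not $n(\log n)^{O(1)}$ either. In
particular, the factor $n^{o(1)}$ in Gordon's theorem cannot be made
polylogarithmic. We have not optimized the exponent $1/15$, and we do not
determine the exact order of $U(n)/n$.

\subsection{Application 2}
A {\em 213-superpattern of order $n$} is a permutation that contains, as a
pattern, every 213-avoiding permutation of length $n$. Such superpatterns
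underlie the upper bounds of~\cite{BCDE,Gordon}. Their length is known to be
$\Omega(n\log n)$~\cite{BCDE} and at most $n^{1+o(1)}$~\cite{Gordon}.
Theorem~\ref{thm:pattern} improves the lower bound to
$n\cdot2^{(\log n)^{1/15}}-3$.

\subsection{Technique}
Fix a point set $P$, and suppose that we have a graph whose every drawing on $P$
encloses at least $m$ points. We attach many copies of it to the two sides of a
path whose nodes are all adjacent to two nodes $a$ and $b$. In a drawing, the
path is increasing in the angle at $a$ and in the angle at $b$. A left copy uses
up an interval of the first angle, and a right copy an interval of the second.

If the sides are chosen at random on many scales, a drawing either wastes a
noticeable fraction of the points that it encloses, or nearly all those points
lie along the path. We then attach such paths to one another in four different
ways. Because two lines cross only once, the same points cannot lie along the
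paths of all four arrangements. Hence some waste is unavoidable. This gives a
graph that encloses more points per node than the one we started with, and we
repeat the construction.

Counting the points inside the triangles of a plane 3-tree is the basis of the
embedding algorithm of Nishat, Mondal, and Rahman~\cite{NMR}. The order defined
by two angles is a geometric form of the orders of Schnyder~\cite{Schnyder89},
and the description of ordered trees by two linear orders is also central
to~\cite{BCDE,Gordon}. The paper~\cite{CLL} has similar two-sided paths, but the
proof of Theorem~\ref{thm:main} does not depend on its theorems.

\subsection{Organization of the paper}
Section~\ref{sec:strips} defines strips and proves the probabilistic lemma used
in all our constructions. Section~\ref{sec:full} builds a strip that forces the
points to lie along its path unless it wastes points. Section~\ref{sec:waste}
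builds a strip that always wastes points. Section~\ref{sec:universal} derives
the two applications.

\section{Strips for plane 3-trees}
\label{sec:strips}

\subsection{Basics}
The symbols $\log$ and $\ln$ denote the binary and the natural logarithm.
Throughout Sections~\ref{sec:strips}--\ref{sec:waste}, $n$ is a sufficiently
large integer,
\[
 h=\left\lceil(\log n)^{1/15}\right\rceil+1,
\]
and $P$ is a fixed set of points, no three collinear, with $n\le|P|\le n^2$. The
graphs that we construct depend on $P$.

A {\em plane 3-tree} is obtained from a triangle by repeatedly inserting a node
into an internal face and joining it to the three nodes of that face. Its
{\em size} is its number of internal nodes. To {\em fill} a face with a plane
3-tree $H$ is to identify the boundary of the face with the external triangle of
$H$. Filling an internal face of a plane 3-tree gives a plane 3-tree. A
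{\em drawing} of a plane 3-tree is a crossing-free straight-line drawing with
all nodes on $P$ in which the external triangle bounds the unbounded face.
Mirror images are allowed. We identify nodes with their points. For a real
number $m$, a plane 3-tree is {\em $m$-heavy} if in each of its drawings at
least $m$ points of $P$ lie in the interior of the external triangle.

A {\em base} consists of two points $a,b\in P$ and one of the two open
half-planes bounded by the line $ab$. For points $p$ and $q$ of that half-plane,
let $\alpha(p)=\angle bap$ and $\beta(p)=\angle abp$. We write $p\prec q$ if $p$
lies in the interior of the triangle $abq$. Equivalently, $\alpha(p)<\alpha(q)$
and $\beta(p)<\beta(q)$. Define
\[
 \Delta(q)=\{p\in P\mid p\prec q\},\qquad t(q)=|\Delta(q)|,\qquad
 \bx(q,q')=\{p\in P\mid q\prec p\prec q'\}.
\]
For points of $P$, the relation $p\prec q$ implies $t(p)<t(q)$.

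\begin{lemma}\label{lem:lines}
The following statements hold for any base.
\begin{enumerate}
\item If $p\prec q$, then the line $pq$ strictly separates $a$ from $b$.
\item Let $f$ and $g$ be affine functions that are positive at $a$ and negative
at $b$. Let $c_1,c_2,c_3$ be points of the half-plane with $f(c_i)<0<g(c_i)$ for
$i\in\{1,3\}$ and $g(c_2)<0<f(c_2)$. Then $c_2\prec c_1$ or $c_3\prec c_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The ray from $q$ through $p$ meets the open segment $ab$, which proves
Statement~1. For Statement~2, scale the functions so that $f(a)=g(a)=1$, and put
$\varphi=-f(b)>0$ and $\psi=-g(b)>0$. For $i\in\{1,3\}$, write
$c_2=\lambda a+\mu b+\tau c_i$ with $\lambda+\mu+\tau=1$. We have $\tau>0$,
since both points are in the half-plane. Evaluating $f$ and $g$ gives
\[
 \mu\varphi<\lambda<\mu\psi .
\]
Hence $\varphi\ne\psi$. If $\varphi<\psi$, then $\lambda$ and $\mu$ are
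positive, so $c_2\prec c_i$ for both values of $i$. If $\varphi>\psi$, then
$\lambda$ and $\mu$ are negative, so $c_i\prec c_2$ for both values of $i$.
\end{proof}

\subsection{Strips and their boxes}
Start from a triangle $abc_k$ with $k\ge1$. For $i=k,k-1,\ldots,1$, insert a
node $c_{i-1}$ into the face $abc_i$. We call $(c_0,\ldots,c_k)$ the
{\em spine}. The faces $ac_{i-1}c_i$ are the {\em left faces}, and the faces
$bc_{i-1}c_i$ are the {\em right faces}. A {\em strip} is obtained by filling
some of these faces. Each filled face is given a {\em load} $m>0$ such that the
graph filling it is $m$-heavy. The {\em weight} of the strip is the sum of its
loads. Its {\em bias} is the fraction of the weight carried by left faces.

The spine is a root path of an orderly spanning tree, namely the tree rooted at
$c_k$ that the realizer of the strip provides~\cite[Section~4]{CLL}. For each
$i<k$, the nodes $a$ and $b$ lie in the two blocks of non-tree neighbors of
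$c_i$, and the filled faces lie on the two sides of the path.

A drawing of a strip of weight $w$ determines a base, with respect to which
$c_0\prec c_1\prec\cdots\prec c_k$. We say that the drawing {\em starts} at
$c_0$ and {\em ends} at $c_k$. Its {\em zone} is
$\Delta(c_k)\setminus\Delta(c_0)$, its {\em box} is $\bx(c_0,c_k)$, and its
{\em waste} is
\[
 u=t(c_k)-t(c_0)-w .
\]
The box is a subset of the zone. The points of $P$ inside the left and right
faces also belong to the zone, so $u\ge0$. In particular, a strip of weight $w$
is $w$-heavy. We also note that a point $p$ inside the left face $ac_{i-1}c_i$
(respectively, the right face $bc_{i-1}c_i$) satisfies $p\prec c_i$ and
$\alpha(p)>\alpha(c_{i-1})$ (respectively, $\beta(p)>\beta(c_{i-1})$).

The {\em concatenation} $\Pi\Pi'$ of two strips is obtained by filling the face
$abc_0$ of $\Pi'$ with $\Pi$, matching $a$ with $a$ and $b$ with $b$. It is a
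strip whose spine is the union of the two spines. Let $\Pi^j$ denote the
concatenation of $j$ copies of $\Pi$. Sizes and weights add under concatenation.
In a drawing of a concatenation, the zones of the parts partition the zone, so
wastes add as well. The boxes of the parts are disjoint subsets of the box. Each
point in the box of an earlier part precedes, in the order $\prec$, each point
in the box of a later part.

Let $\Pi_1,\ldots,\Pi_q$ be strips of the same weight $w$, with positive
probabilities $\pi_1,\ldots,\pi_q$ that sum to one. This family is
{\em $(D,C)$-pinned} if, for any drawings of $\Pi_1,\ldots,\Pi_q$ with a common
base and with wastes $u_1,\ldots,u_q$, the union of their boxes has at least
\[
 D\Bigl(w-C\sum_{\sigma=1}^q\pi_\sigma u_\sigma\Bigr)
\]
points. A single strip is $(D,C)$-pinned if this holds with $q=1$. The property
is preserved when $D>0$ is decreased or $C>0$ is increased. A concatenation of
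$(D,C)$-pinned strips is $(D,C)$-pinned.

\subsection{The repetition lemma}
Each member of a pinned family may have a drawing with no waste and a nearly
empty box. The next lemma combines the members into one strip for which this is
impossible.

\begin{lemma}\label{lem:repeat}
Let $\Sigma$ be a strip of weight $s$, called the {\em spacer}. Let
$\Pi_1,\ldots,\Pi_q$, with $q\le4$, be a $(D,C)$-pinned family of strips of
weight $w=Ms$, where $M\ge2$ is an integer and each probability is at least
$\rho$. Suppose that $K=M/\rho$ satisfies $K\ge64$ and $C\ge K^4$. Let
$N\ge K^3\ln|P|$ be an integer such that each $\pi_\sigma N$ is an integer. Then
there is a sequence $\sigma_1,\ldots,\sigma_N$, containing each $\sigma$ exactly
$\pi_\sigma N$ times, such that
\[
 \Pi=\Pi_{\sigma_1}\Sigma\,\Pi_{\sigma_2}\Sigma\cdots\Pi_{\sigma_N}\Sigma
\]
is $(\kappa D,C/\kappa)$-pinned, where $\kappa=(M-1)/(M+1)$.
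\end{lemma}
\begin{proof}
The weight of $\Pi$ is $W=N(M+1)s$. A {\em frame} is a base together with two
points $c\prec c'$ of $P$. There are at most $|P|^4$ frames.

\paragraph{Costs.}
Fix a frame, and give each point $p$ the {\em position} $2(t(p)-t(c))/s$.
Consider the drawings of $\Pi_\sigma$ with this base whose start $e$ and end
$e'$ satisfy $c\preceq e$ and $e'\preceq c'$. The {\em location} of such a
drawing is the integer part of the position of $e$. Let $u_\sigma(z)$ be the
least waste of such a drawing with location $z$, or $\infty$ if there is none.
Define
\[
 f_\sigma(z)=\min\left\{\frac1{\pi_\sigma},\ \frac{C\,u_\sigma(z)}{w}\right\},
 \qquad
 \bar f(z)=\sum_\sigma\pi_\sigma f_\sigma(z).
\]
Let $X(z)$ be the number of points of $\bx(c,c')$ whose positions are in
$[z,z+2M+2)$. We claim that
\begin{equation}\label{eq:local}
 X(z)\ge Dw\,(1-\bar f(z)).
\end{equation}
If $f_\sigma(z)=1/\pi_\sigma$ for some $\sigma$, then the right-hand side is not
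positive. Otherwise, each $\Pi_\sigma$ has a drawing with location $z$ and waste
$u_\sigma(z)<w/(C\rho)=Ks/C\le s/2$. The position of its end is less than
$z+1+2M+1$, so every point of its box is counted by $X(z)$.
Inequality~\eqref{eq:local} follows because the family is pinned.

\paragraph{Choice of the sequence.}
Let $E=4N/K^3$. Call a sequence $(z_1,\ldots,z_N)$ of integers {\em admissible}
if the numbers $z_i-(i-1)(2M+2)$ are nondecreasing and lie in $[0,E]$. The
number of admissible sequences is
\[
 \binom{N+\lfloor E\rfloor}{N}
 \le\left(\frac{\mathrm e\,(N+E)}{E}\right)^{E}
 \le K^{3E}\le\exp(N/K^2),
\]
where the last step uses $12\ln K\le K$. Draw $\sigma_1,\ldots,\sigma_N$
independently according to $\pi$. For a fixed frame and a fixed admissible
sequence, the variables $f_{\sigma_i}(z_i)$ are independent and lie in
$[0,1/\rho]$. By Hoeffding's inequality~\cite{Hoeffding}, the inequality
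\begin{equation}\label{eq:average}
 \sum_{i=1}^N f_{\sigma_i}(z_i)\ \ge\ \sum_{i=1}^N\bar f(z_i)-\frac NM
\end{equation}
fails with probability at most $\exp(-2N/K^2)$. Hence the probability that it
fails for some frame and some admissible sequence is at most
$|P|^4\exp(-N/K^2)$. This is less than $(N+1)^{-4}$, because $K\ge64$ and
$N\ge K^3\ln|P|\ge3K^3$ give $4\ln|P|\le N/(16K^2)$ and
$4\ln(N+1)\le N/(2K^2)$.

There are at most $(N+1)^4$ possible vectors of frequencies, and
$(\pi_1N,\ldots,\pi_qN)$ is the most likely one. Therefore some sequence with
exactly these frequencies satisfies~\eqref{eq:average} for all frames and all
admissible sequences. We fix such a sequence.

\paragraph{Verification.}
Take a drawing of $\Pi$ with start $c$, end $c'$, and waste $u$. We must show
$|\bx(c,c')|\ge D(\kappa W-Cu)$, so we may assume $u<W/C$. In the frame of this
drawing, let $z_i$ be the location of the part $\Pi_{\sigma_i}$. The zone of
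each $\Pi_{\sigma_i}\Sigma$ has at least $(M+1)s$ points. It follows that
$z_1\ge0$, that $z_{i+1}\ge z_i+2M+2$, and that
\[
 z_N-(N-1)(2M+2)\le\frac{2u}{s}<\frac{2N(M+1)}{C}\le E .
\]
Thus $(z_1,\ldots,z_N)$ is admissible, and the intervals $[z_i,z_i+2M+2)$ are
disjoint. The waste of the part $\Pi_{\sigma_i}$ is at least
$wf_{\sigma_i}(z_i)/C$, so $\sum_if_{\sigma_i}(z_i)\le Cu/w$.
By~\eqref{eq:local} and~\eqref{eq:average},
\[
 |\bx(c,c')|\ge\sum_{i=1}^N X(z_i)
 \ge Dw\Bigl(N-\frac NM-\frac{Cu}{w}\Bigr)=D(\kappa W-Cu).
\]
\end{proof}

In every application of Lemma~\ref{lem:repeat}, $1/\rho$ is an integer and the
probabilities are multiples of $\rho$. We always take for $N$ the least multiple
of $1/\rho$ that is at least $K^3\ln|P|$.

\section{Strips with nearly full boxes}
\label{sec:full}
This section constructs a $(1-\varepsilon,O(h^{12}))$-pinned strip for any
constant $\varepsilon>0$. The main step doubles the parameter $D$. Two long runs
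of strips with different biases either have mostly disjoint boxes, or they stay
together for a long stretch. In the second case, many points of that stretch
serve a left face in one drawing and a right face in the other, which places
them in the box.

\begin{lemma}\label{lem:double}
Let $\Pi^+$ and $\Pi^-$ be $(D,C)$-pinned strips of weight $s$ with biases $x^+$
and $x^-$, and let $\Sigma$ be any strip of weight $s$, with bias $x^0$. Suppose
that $2D\le\eta\le x^+-x^-$. Let $\pi^+$ and $\pi^-$ be multiples of $\rho$ with
$\pi^++\pi^-=1$ and $\pi^\pm\ge\rho$, where $1/\rho$ is an integer. Let
$M>8/\eta$ be an integer with $M/\rho\ge64$ and $C\ge(M/\rho)^4$. Then some
concatenation of copies of $\Pi^+$, $\Pi^-$, and $\Sigma$ is
\[
 \left(2\kappa D,\ \frac{C+2/\eta}{2\rho\kappa}\right)\mbox{-pinned},
 \qquad\mbox{where }\ \kappa=1-\frac{8}{\eta M}.
\]
Its weight is $N(M+1)s$, with $N$ as above, and its bias is
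$\bigl(M(\pi^+x^++\pi^-x^-)+x^0\bigr)/(M+1)$.
\end{lemma}
\begin{proof}
Take drawings of $(\Pi^+)^M$ and $(\Pi^-)^M$ with a common base and with wastes
$u^+$ and $u^-$. Let $X$ be the number of points in the union of their boxes. We
first show
\begin{equation}\label{eq:double}
 X\ \ge\ 2D\left(Ms-\frac{6s}{\eta}
 -\Bigl(\frac C2+\frac1\eta\Bigr)(u^++u^-)\right).
\end{equation}
Let $Q^\pm_1,\ldots,Q^\pm_M$ be the boxes of the $M$ copies of $\Pi^\pm$, in
order. Since $\Pi^\pm$ is pinned, any $k$ of these boxes contain at least
$D(ks-Cu^\pm)$ points in total. Let $Y^-=Q_1^-\cup\cdots\cup Q_M^-$. If at most
one of the boxes $Q_i^+$ meets $Y^-$, then
$X\ge D((M-1)s-Cu^+)+D(Ms-Cu^-)$, which implies~\eqref{eq:double}.

Otherwise, let $i<i'$ be the first and the last index for which the box of the
copy of $\Pi^+$ meets $Y^-$. Choose $p\in Q^+_i\cap Q^-_j$ and
$p'\in Q^+_{i'}\cap Q^-_{j'}$. Then $p\prec p'$, and hence $j\le j'$. Put
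\[
 \ell=t(p')-t(p),\qquad k^+=i'-i-1,\qquad k^-=\max\{j'-j-1,0\}.
\]
The $k^+$ copies of $\Pi^+$ strictly between the $i$-th and the $i'$-th start
after $p$ and end before $p'$. The same holds for the $k^-$ copies of $\Pi^-$
strictly between the $j$-th and the $j'$-th. Comparing zones gives
\begin{equation}\label{eq:length}
 k^\pm s\ \le\ \ell\ \le\ (k^\pm+2)s+u^\pm .
\end{equation}
Consider the sets
\[
 A=\{y\in\Delta(p')\mid\alpha(y)>\alpha(p)\},\qquad
 B=\{y\in\Delta(p')\mid\beta(y)>\beta(p)\}.
\]
Both are subsets of $\Delta(p')\setminus\Delta(p)$, which has $\ell$ points, and
$A\cap B=\bx(p,p')$. The left faces of the $k^+$ copies of $\Pi^+$ show that
$|A|\ge x^+k^+s$. The right faces of the $k^-$ copies of $\Pi^-$ show that
$|B|\ge(1-x^-)k^-s$. By~\eqref{eq:length},
\[
 |\bx(p,p')|\ge|A|+|B|-\ell\ge\eta\ell-4s-u^+-u^- .
\]
Since $0<2D/\eta\le1$ and a cardinality is nonnegative, we obtain
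\[
 |\bx(p,p')|\ge 2D\ell-\frac{2D}{\eta}\,(4s+u^++u^-).
\]
Now consider three sets: $\bx(p,p')$, the union of the boxes $Q^+_r$ with
$r\notin[i,i']$, and the union of the boxes $Q^-_r$ with $r\notin[j,j']$. Each
point of the last two sets precedes $p$ or follows $p'$. The second set avoids
$Y^-$ by the choice of $i$ and $i'$. So the three sets are disjoint, and all are
counted by $X$. By~\eqref{eq:length}, the second and the third have at least
$D((M-2)s-\ell-Cu^+)$ and $D((M-2)s-\ell-Cu^-)$ points, respectively. Adding the
three bounds cancels $\ell$ and, as $\eta\le1$, gives~\eqref{eq:double}.

We have $u^++u^-\le(\pi^+u^++\pi^-u^-)/\rho$. Therefore the family consisting of
$(\Pi^+)^M$ and $(\Pi^-)^M$ is
$\bigl(2\kappa_1D,\,(C+2/\eta)/(2\rho\kappa_1)\bigr)$-pinned, where
$\kappa_1=1-6/(\eta M)$. The second parameter is at least $C$, because
$\rho\le1/2$. Apply Lemma~\ref{lem:repeat} with the spacer $\Sigma$. The lemma
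follows from $\kappa_1(M-1)/(M+1)\ge\kappa$.
\end{proof}

Let $H$ be an $m$-heavy plane 3-tree with $m>0$, and let
$d=\lceil m/4^h\rceil+1$. A {\em left} (respectively, {\em right}) {\em brick}
is a strip with spine $(c_0,\ldots,c_d)$ in which exactly one face is filled,
namely a left (respectively, right) face, with the graph $H$ and the load $m$.
The box of any drawing of a brick contains the $d-1$ inner nodes of the spine.
So a brick is $(4^{-h},C)$-pinned for every $C$.

Let $0<\varepsilon<1$ be a constant. Put $\gamma=1/\lceil20/\varepsilon\rceil$
and $\kappa=1-4/h$. The following procedure always applies
Lemma~\ref{lem:double} with $M=h^3$.

\paragraph{Procedure $\saturate(H,m)$}
\begin{enumerate}[Step 1.]
\item For each multiple $x$ of $h^{-2}$ in $[0,1]$, let $\Pi_x$ be a
concatenation of $xh^2$ left bricks and $(1-x)h^2$ right bricks. Let
$D=4^{-h}$, $C=16h^{12}$, and $r=0$.

\item While $D<\gamma$, do the following. Let $\xi=\lceil Dh^2\rceil/h^2$.
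Simultaneously for all multiples $x$ of $h^{-2}$ in $[r+\xi,\,1-r-\xi]$, replace
$\Pi_x$ by the strip that Lemma~\ref{lem:double} gives for
$\Pi^\pm=\Pi_{x\pm\xi}$, $\Sigma=\Pi_x$, $\eta=2\xi$, and $\pi^\pm=\rho=1/2$.
Then replace $(D,C,r)$ by $(2\kappa D,\ (C+h^2)/\kappa,\ r+\xi)$.

\item Let $\Pi^+=\Pi_{1-r}$, $\Pi^-=\Pi_r$, $\eta=1-10\gamma$, and
$\rho=\gamma^2$. Replace $C$ by $\max\{C,(h^3/\rho)^4\}$.

\item Repeat the following $1/\gamma$ times. Replace $D$ by $\min\{D,\eta/2\}$.
Simultaneously replace $\Pi^+$ (respectively, $\Pi^-$) by the strip that
Lemma~\ref{lem:double} gives for $\pi^+=1-\rho$ and $\Sigma=\Pi^+$
(respectively, $\pi^-=1-\rho$ and $\Sigma=\Pi^-$). Then replace $(D,C)$ by
$(2\kappa D,\ (C+4)/(2\rho\kappa))$.

\item Return $\Pi^+$.
\end{enumerate}

\begin{lemma}\label{lem:saturate}
The output of $\saturate(H,m)$ is a $(1-\varepsilon,O(h^{12}))$-pinned
concatenation of $(\log n)^{O(h)}$ bricks. The implied constants depend only on
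$\varepsilon$.
\end{lemma}
\begin{proof}
Step~2 maintains the following invariant: the strips $\Pi_x$ with
$x\in[r,1-r]$ have the same weight, each is $(D,C)$-pinned, and the bias of
$\Pi_x$ is $x$. Indeed, in each iteration $\eta\ge2D$ and $\eta\ge2/h^2$. Hence
$8/(\eta M)\le4/h$ and $2/\eta\le h^2$. Also $C\ge16h^{12}=(M/\rho)^4$. So
Lemma~\ref{lem:double} applies and restores the invariant.

Each iteration multiplies $D$ by $2\kappa\ge3/2$, so Step~2 has at most $4h$
iterations. The values of $D$ at the beginnings of these iterations are less
than $\gamma$ and grow geometrically, so their sum is at most $3\gamma$. At the
end of Step~2 we therefore have
\[
 D\ge\gamma,\qquad r\le3\gamma+\frac4h\le4\gamma,\qquad
 C\le(16h^{12}+4h^3)\,\kappa^{-4h}=O(h^{12}).
\]

An iteration of Step~4 lowers the bias of $\Pi^+$, and raises that of $\Pi^-$,
by at most $\rho$. The two biases thus remain at least $1-5\gamma$ and at most
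$5\gamma$, respectively, and their difference remains at least $\eta\ge1/2$. The
two strips keep equal weights. Hence Lemma~\ref{lem:double} applies in each
iteration, and both strips stay $(D,C)$-pinned. Each iteration multiplies $D$ by
at least $3/2$ until $D\ge\eta/2$, and every later iteration ends with
$D=\kappa\eta$. Since $(3/2)^{1/\gamma-1}\gamma\ge1/2$, the final value is
$\kappa\eta\ge1-11\gamma\ge1-\varepsilon$. Step~4 has a constant number of
iterations, so $C$ remains $O(h^{12})$.

Finally, each of the $O(h)$ iterations multiplies the number of bricks by
$N(M+1)=h^{O(1)}\ln|P|=(\log n)^{O(1)}$.
\end{proof}

\section{Strips with unavoidable waste}
\label{sec:waste}
This section raises the parameter $D$ above one, which is impossible without
waste. So far all spines have had the same base. We now also attach strips whose
base is an edge from the spine to $a$ or to $b$.

Let $\Sigma$ be a strip of weight $v$. For $\sigma\in\{1,2,3\}$, let
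$\Lambda_\sigma$ be the strip with spine $(c^-,c,c^+)$ and two filled faces,
defined as follows. Its {\em first arm} is a copy of $\Sigma^{4+\sigma}$, with
load $(4+\sigma)v$. Its {\em second arm} is a copy of $\Sigma^{8-\sigma}$, with
load $(8-\sigma)v$.
\begin{itemize}
\item If $\sigma\in\{1,3\}$, the first arm fills the face $ac^-c$ and has base
nodes $a$ and $c$. The second arm fills the face $bcc^+$ and has base nodes $b$
and $c$.
\item If $\sigma=2$, the first arm fills the face $bc^-c$ and has base nodes $b$
and $c$. The second arm fills the face $acc^+$ and has base nodes $a$ and $c$.
\end{itemize}
Let $\Theta_0=\Sigma^{14}$, and let
$\Theta_\sigma=\Sigma\,\Lambda_\sigma\,\Sigma$ for $\sigma\in\{1,2,3\}$. Each of
these four strips contains $14$ copies of $\Sigma$ and has weight $14v$.

\begin{lemma}\label{lem:four}
There is an absolute constant $0<\varepsilon<1$ with the following property. If
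$\Sigma$ is $(1-\varepsilon,C)$-pinned with $C\ge1$, then the family
$\Theta_0,\ldots,\Theta_3$ with equal probabilities is
$(1+\varepsilon/14,\ 56C/\varepsilon)$-pinned.
\end{lemma}
\begin{proof}
Take drawings of the four strips with a common base. If one of them has waste at
least $\varepsilon v/C$, then the required lower bound is not positive. So
suppose that all four wastes are less than $\varepsilon v/C$. We assume that the
union of the four boxes has fewer than $(14+\varepsilon)v$ points, and derive a
contradiction.

We write $F\approx F'$ if $F$ and $F'$ are numbers that differ by
$O(\varepsilon v)$, or sets whose symmetric difference has $O(\varepsilon v)$
points. The implied constants in this proof are absolute, and $\varepsilon$ is
chosen small enough with respect to them.

In each drawing, the zones of the $14$ copies of $\Sigma$, each taken with
respect to its own base, are disjoint subsets of the zone of the drawing. Hence
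each copy has waste less than $\varepsilon v/C$. Its zone has at most
$(1+\varepsilon)v$ points. Since $\Sigma$ is pinned, its box has at least
$(1-2\varepsilon)v$ points.

Let $Q_1,\ldots,Q_{14}$ be the boxes of the copies of $\Sigma$ in $\Theta_0$,
and let $Y$ be their union. Let $y$ and $y'$ be the start and the end of the
drawing of $\Theta_0$, and let $Z$ be its zone. Then $Z\approx Y$. By our
assumption, the union of the four boxes is also $\approx Y$.

\paragraph{The four drawings use the same points.}
Fix $\sigma\in\{1,2,3\}$. In the drawing of $\Theta_\sigma$, let $F$ and $F'$ be
the boxes of the first and the last copy of $\Sigma$, and let
\[
 R=\Delta(c)\setminus\Delta(c^-),\qquad R'=\Delta(c^+)\setminus\Delta(c).
\]
All but $O(\varepsilon v)$ points of $F\cup F'$ are in $Y$. In particular, there
are points $p\in F\cap Y$ and $p'\in F'\cap Y$, and so
\[
 y\prec p\prec c^-\prec c\prec c^+\prec p'\prec y' .
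\]
It follows that $R\cup R'\subseteq Z$. The sets $F,R,R',F'$ are disjoint, and
their sizes are approximately $v$, $(4+\sigma)v$, $(8-\sigma)v$, and $v$.
Therefore $Y\approx F\cup R\cup R'\cup F'$. Consequently, the intersections of
$Y$ with $\Delta(c^-)$, $\Delta(c)$, and $\Delta(c^+)$ have approximately $v$,
$(5+\sigma)v$, and $13v$ points, respectively.

If one of these intersections contains a point of $Q_i$, then it contains all of
$Q_1,\ldots,Q_{i-1}$. So, for each $j$, it is a subset or a superset of
$Q_1\cup\cdots\cup Q_j$. Comparing sizes, we obtain
\begin{equation}\label{eq:same}
 R\approx Q_2\cup\cdots\cup Q_{5+\sigma},\qquad
 R'\approx Q_{6+\sigma}\cup\cdots\cup Q_{13}.
\end{equation}
Let $c_\sigma$ denote the point $c$ of this drawing. From $y\prec c_\sigma\prec
y'$ and $Z\approx Y$, we get $t(c_\sigma)\approx t(y)+(5+\sigma)v$. Hence
\begin{equation}\label{eq:times}
 t(c_1)<t(c_2)<t(c_3).
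\end{equation}

\paragraph{Two lines.}
The boxes of the $4+\sigma$ copies of $\Sigma$ in the first arm are disjoint
subsets of $R$, so they cover all but $O(\varepsilon v)$ points of $R$. Let $L$
consist of the points of $Q_2\cup\cdots\cup Q_6$ that lie in such a box in each
of the three drawings. By~\eqref{eq:same}, $|L|\approx5v$.

Choose $q\in L$. It lies in one of the boxes $Q_i$ and in one box of each first
arm. These four boxes have at most $4(1+\varepsilon)v<|L|$ points in total, so
some $q'\in L$ lies in none of them. The points $q$ and $q'$ are then comparable
with respect to the common base, and also with respect to the base of each first
arm. By Lemma~\ref{lem:lines}(1), the line $qq'$ separates $a$ from $b$, $a$
from $c_1$, $b$ from $c_2$, and $a$ from $c_3$. Let $f$ be an affine function
that vanishes on this line and is positive at $a$. Then
\[
 f(b)<0,\qquad f(c_1)<0,\qquad f(c_2)>0,\qquad f(c_3)<0 .
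\]
The same argument, applied to the second arms and to
$Q_9\cup\cdots\cup Q_{13}$, gives a line that separates $a$ from $b$, $b$ from
$c_1$, $a$ from $c_2$, and $b$ from $c_3$. An affine function $g$ that vanishes
on this line and is positive at $a$ satisfies
\[
 g(b)<0,\qquad g(c_1)>0,\qquad g(c_2)<0,\qquad g(c_3)>0 .
\]
By Lemma~\ref{lem:lines}(2), we have $c_2\prec c_1$ or $c_3\prec c_2$. Either
relation contradicts~\eqref{eq:times}.
\end{proof}

\begin{lemma}\label{lem:round}
There is an absolute constant $\delta>0$ with the following property. Let $H$ be
an $m$-heavy plane 3-tree of size $z\ge2^h$, where $0<m\le2^hz$. Then, for some
positive integer $\nu\le(\log n)^{O(h)}$, there is a
$(1+\delta h^{-12})\nu m$-heavy plane 3-tree whose size is between $\nu z$ and
$(1+2^{2-h})\nu z$.
\end{lemma}
\begin{proof}
Let $\varepsilon$ be the constant of Lemma~\ref{lem:four}, and let $\Pi^*$ be
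the output of $\saturate(H,m)$. By Lemma~\ref{lem:saturate}, the strip
$\Sigma=(\Pi^*)^h$ is $(1-\varepsilon,O(h^{12}))$-pinned. By
Lemma~\ref{lem:four}, the family $\Theta_0,\ldots,\Theta_3$ built from $\Sigma$
is $(1+\varepsilon/14,C)$-pinned for some $C=O(h^{12})$. We may assume
$C\ge(56h)^4$. Apply Lemma~\ref{lem:repeat} to this family, with the spacer
$\Pi^*$, $M=14h$, and $\rho=1/4$. Since $h$ is large, the resulting strip $\Pi$
is $(D,2C)$-pinned with $D=1+\varepsilon/15$.

Let $\nu$ be the number of bricks in $\Pi$, including those in the arms. Then
$\nu\le(\log n)^{O(h)}$, and the weight of $\Pi$ is $w=\nu m$. Consider any
drawing of $\Pi$, with waste $u$. Its box is a subset of its zone, so
\[
 w+u\ \ge\ D(w-2Cu),\qquad\mbox{that is,}\qquad
 u\ \ge\ \frac{D-1}{1+2CD}\,w .
\]
Hence $u\ge\delta h^{-12}w$ for an absolute constant $\delta>0$. The zone lies
inside the external triangle, so $\Pi$ is $(1+\delta h^{-12})\nu m$-heavy.

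Each brick has size $z+d$, where $d\le m/4^h+2\le z/2^h+2$. The only other
contribution to the size of $\Pi$ is two nodes for each copy of a strip
$\Lambda_\sigma$, which is less than one node per brick. Since $z\ge2^h$, we
have $d+1\le2^{2-h}z$. This gives the bounds on the size.
\end{proof}

\section{Universal point sets and superpatterns}
\label{sec:universal}
This section iterates Lemma~\ref{lem:round} and then removes the assumption that
the external face is prescribed. A {\em planar 3-tree} is the abstract graph
underlying a plane 3-tree.

\begin{theorem}\label{thm:main}
Let $n$ be sufficiently large. If every $n$-node planar 3-tree has a
crossing-free straight-line drawing with its nodes on a point set $P$, then
$|P|\ge n\cdot2^{(\log n)^{1/15}}$. In particular,
$U(n)\ge n\cdot2^{(\log n)^{1/15}}$.
\end{theorem}
\begin{proof}
We have $|P|\ge n$, and we may assume $|P|\le n^2$. A sufficiently small
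perturbation of $P$ preserves the finitely many crossing-free drawings on $P$.
So we may also assume that no three points are collinear, and the results of
Sections~\ref{sec:strips}--\ref{sec:waste} apply.

Start with any plane 3-tree of size $z=2^h$. It is $m$-heavy for $m=z$, since
its internal nodes occupy distinct points. As long as $m<2^hz$, replace the
graph and the numbers $m$ and $z$ by those given by Lemma~\ref{lem:round}. Each
application multiplies the ratio $m/z$ by at least
\[
 \frac{1+\delta h^{-12}}{1+2^{2-h}}\ \ge\ 1+\frac{\delta}{2}\,h^{-12},
\]
so the process stops after $O(h^{13})$ applications. Each application multiplies
$z$ by at most $(\log n)^{O(h)}$. We end with a $2^hz$-heavy plane 3-tree $H$
whose size $z$ satisfies
\[
 \log z=O(h^{14}\log\log n)=o(\log n).
\]

Let $k=\lfloor(n-3)/(z+1)\rfloor$. Take a plane 3-tree with $n-kz\ge k+3$ nodes.
It has at least $k$ internal faces, and we fill $k$ of them with copies of $H$.
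The resulting graph $G$ is an $n$-node planar 3-tree, so it has a crossing-free
straight-line drawing on $P$. Since $G$ is maximal planar, its facial cycles are
the same in every embedding. The unbounded face of the drawing is an internal
face of at most one copy of $H$. Each of the other copies is drawn inside its
own external triangle, and these triangles have disjoint interiors. Since
$z=n^{o(1)}$, we conclude
\[
 |P|\ \ge\ (k-1)\,2^hz\ \ge\ 2^{h-1}n\ \ge\ n\cdot2^{(\log n)^{1/15}} .
\]
\end{proof}

\begin{fact}[see~\cite{BCDE}]\label{fact:pattern}
If there is a 213-superpattern of order $n$ and length $L$, then $U(n)\le L+3$.
\end{fact}

\begin{theorem}\label{thm:pattern}
For all sufficiently large $n$, every 213-superpattern of order $n$ has length
at least $n\cdot2^{(\log n)^{1/15}}-3$.
\end{theorem}
\begin{proof}
Combine Fact~\ref{fact:pattern} with Theorem~\ref{thm:main}.
\end{proof}

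\begin{thebibliography}{99}

\bibitem{BCDE}
M.~J. Bannister, Z.~Cheng, W.~E. Devanny, and D.~Eppstein.
\newblock Superpatterns and universal point sets.
\newblock {\em Journal of Graph Algorithms and Applications}, 18(2):177--209, 2014.

\bibitem{CHK}
J.~Cardinal, M.~Hoffmann, and V.~Kusters.
\newblock On universal point sets for planar graphs.
\newblock {\em Journal of Graph Algorithms and Applications}, 19(1):529--547, 2015.

\bibitem{CLL}
Y.-T. Chiang, C.-C. Lin, and H.-I. Lu.
\newblock Orderly spanning trees with applications.
\newblock {\em SIAM Journal on Computing}, 34(4):924--945, 2005.
\newblock arXiv:cs/0102006.

\bibitem{CK}
M.~Chrobak and H.~Karloff.
\newblock A lower bound on the size of universal sets for planar graphs.
\newblock {\em SIGACT News}, 20(4):83--86, 1989.

\bibitem{FPP}
H.~de~Fraysseix, J.~Pach, and R.~Pollack.
\newblock How to draw a planar graph on a grid.
\newblock {\em Combinatorica}, 10:41--51, 1990.

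\bibitem{TOPP}
E.~D. Demaine, J.~S.~B. Mitchell, and J.~O'Rourke, editors.
\newblock {\em The Open Problems Project}.
\newblock Problem 45: Smallest universal set of points for planar graphs.

\bibitem{FSSS}
S.~Felsner, H.~Schrezenmaier, F.~Schr\"oder, and R.~Steiner.
\newblock Linear size universal point sets for classes of planar graphs.
\newblock In {\em Proceedings of the 39th International Symposium on
Computational Geometry}, 2023.

\bibitem{FT}
R.~Fulek and C.~D. T\'oth.
\newblock Universal point sets for planar three-trees.
\newblock {\em Journal of Discrete Algorithms}, 30:101--112, 2015.

\bibitem{Gordon}
T.~Gordon.
\newblock Almost linear universal point sets for planar graphs.
\newblock arXiv:2609.10916, 2026.

\bibitem{GMPP}
P.~Gritzmann, B.~Mohar, J.~Pach, and R.~Pollack.
\newblock Embedding a planar triangulation with vertices at specified points.
\newblock {\em American Mathematical Monthly}, 98(2):165--166, 1991.

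\bibitem{Hoeffding}
W.~Hoeffding.
\newblock Probability inequalities for sums of bounded random variables.
\newblock {\em Journal of the American Statistical Association}, 58:13--30, 1963.

\bibitem{Kurowski}
M.~Kurowski.
\newblock A 1.235 lower bound on the number of points needed to draw all
$n$-vertex planar graphs.
\newblock {\em Information Processing Letters}, 92(2):95--98, 2004.

\bibitem{Mohar}
B.~Mohar.
\newblock Universal point sets for planar graphs.
\newblock {\em Open Problem Garden}, 2007.

\bibitem{NMR}
R.~I. Nishat, D.~Mondal, and M.~S. Rahman.
\newblock Point-set embeddings of plane 3-trees.
\newblock {\em Computational Geometry: Theory and Applications}, 45(3):88--98, 2012.

\bibitem{SSS}
M.~Scheucher, H.~Schrezenmaier, and R.~Steiner.
\newblock A note on universal point sets for planar graphs.
\newblock {\em Journal of Graph Algorithms and Applications}, 24(3):247--267, 2020.

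\bibitem{Schnyder89}
W.~Schnyder.
\newblock Planar graphs and poset dimension.
\newblock {\em Order}, 5:323--343, 1989.

\bibitem{Schnyder90}
W.~Schnyder.
\newblock Embedding planar graphs on the grid.
\newblock In {\em Proceedings of the First Annual ACM-SIAM Symposium on
Discrete Algorithms}, pages 138--148, 1990.

\end{thebibliography}
\end{document}
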